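# A short proof that abelian surfaces over totally real fields are potentially modular

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of the theorem of Boxer, Calegari, Gee and Pilloni that abelian surfaces and genus two curves over totally real fields are potentially automorphic and satisfy the Hasse–Weil conjecture. We patch only classical forms of weight two and level prime to $p$, and bound the support of the patched module from below by Krull's height theorem. This gives a minimal modularity lifting theorem. A complete curve in the moduli space of abelian surfaces shows that a minimal theorem is enough.

## 1. Introduction

### 1.1. Our main theorems

Let $X$ be a smooth projective variety of dimension $m$ over a number field. The Hasse–Weil conjecture concerns the zeta function of $X$, completed by a conductor, Gamma factors and Euler factors at the bad places. It predicts that this function $\xi(s)$ is meromorphic on $\mathbf C$ and satisfies $\xi(s)=\pm\xi(m+1-s)$. Taylor [Ta] proved it for curves of genus one over totally real fields. The next case is due to Boxer, Calegari, Gee and Pilloni [BCGP1], whose two main theorems we reprove.

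**Theorem 1.1.1.** *The Hasse–Weil conjecture holds for abelian surfaces and genus two curves over totally real fields.*

**Theorem 1.1.2.** *An abelian surface or genus two curve $X$ over a totally real field $F$ is potentially automorphic. That is, there are a finite Galois extension $L/F$ and algebraic cuspidal automorphic representations $\Pi_i$ of $\mathrm{GL}_{n_i}(\mathbf A_L)$ such that, for every finite place $w$ of $L$ and every $\ell$ prime to $w$,*
$$\mathrm{WD}\big(H^1(X_{\overline F},\overline{\mathbf Q}_\ell)|_{G_{L_w}}\big)^{F\text{-ss}}\cong\bigoplus_i\mathrm{rec}\big(\Pi_{i,w}|\det|^{(1-n_i)/2}\big).$$

Both follow from the next result, whose terms are defined in §2.1.

**Theorem 1.1.3.** *Let $F\ne\mathbf Q$ be totally real and let $p\ge5$ be unramified in $F$. Let $A$ and $B$ be abelian surfaces over $F$ with polarizations of degree prime to $p$ and with the same residual representation $\bar\rho:G_F\to\mathrm{GSp}_4(\mathbf F_p)$. Suppose that:*

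1. *$\bar\rho$ is large;*
2. *$A$ and $B$ are generic at every $v\mid p$;*
3. *$\bar\rho$ is unobstructed wherever $A$ or $B$ has bad reduction.*

*If $B$ is modular, then so is $A$.*

### 1.2. An overview of our argument

Put $d=[F:\mathbf Q]$. Hilbert–Siegel eigenforms of weight two contribute to coherent cohomology in degrees $0,\dots,d$. The Calegari–Geraghty method [CG1] asks for local-global compatibility at $p$ for torsion classes in all these degrees. The proof in [BCGP1] gets around this with higher Hida theory, higher Coleman theory and étale descent. It also needs a geometric doubling theorem and Ihara avoidance. We replace these five ingredients by three observations.

*Counting relations.* Patch $H^0$ alone, and localize the resulting module at the characteristic zero eigenform $f_0$ attached to $B$. A Hecke operator at the bad places cuts the contribution of $B$ to $H^0$ down to one line. Arthur's multiplicity formula then shows that its contribution to $H^1$ has dimension $d$. The localized module therefore has one generator and at most $d$ relations. By Krull's theorem its support has codimension at most $d$, which is the bound that the Taylor–Wiles count requires.

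*Doubling for one form.* We still need the Galois representation on this module to have two unramified lines at each $v\mid p$. Since the module is cyclic, each line can be detected on any one generator. A Fourier coefficient of the corresponding $v$-stabilization is a generator as soon as it is nonzero on $f_0$. This is a statement about a single principal series representation.

*A minimal switch.* The boundary of the Satake compactification of the Siegel threefold has codimension two, so the threefold contains complete curves. Applying Moret-Bailly's theorem to such a curve produces an auxiliary surface with no new places of bad reduction.

### 1.3. An outline of the paper

Sections 2 and 3 recall the standard results we use and construct the Hecke operator. Section 4 treats doubling, and §5 proves Theorem 1.1.3. Section 6 carries out the switch and deduces the other two theorems.

### 1.4. Some further remarks

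**1.4.1. Earlier work.** Localizing a patched object at an automorphic point of characteristic zero is an idea of Khare and Thorne [KT]. Calegari and Geraghty suggested in [CG2, §1.2] that it should give a minimal lifting theorem in weight two over $\mathbf Q$. That is the closest antecedent of Theorem 1.1.3. Doubling goes back to Gross [Gr] and was developed by Wiese and in [CG1, CG2].

The switch between two primes is due to Wiles and Taylor. From [BCGP1, §9] we take the idea of switching to an induced representation, the division into cases, and the method of choosing $p$. The three observations of §1.2 are, as far as we know, new in this setting.

The later paper [BCGP2] proves modularity theorems over $\mathbf Q$ using a classicality theorem in the style of Pan; [Ge] surveys both papers. We use no result of [BCGP1] or [BCGP2]. We do not recover their non-minimal lifting theorems or their results on modularity without base change.

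**1.4.2. The work of Arthur.** Like [BCGP1], we use Arthur's classification [Ar, GT], and we inherit whatever conditions attach to it. We also use Su's theorem [Su], the coherent analogue of Franke's theorem, which we cite from the arXiv.

## 2. Background material

### 2.1. Notation and conventions

We write $\varepsilon$ for the cyclotomic character, $\mathrm{Frob}_v$ for a geometric Frobenius, $I_v$ for inertia, and $q_v$ for the size of the residue field. We fix isomorphisms $\mathbf C\cong\overline{\mathbf Q}_\ell$.

For an abelian surface $A/F$ put $\rho_{A,p}=H^1(A_{\overline F},\mathbf Z_p)$. A polarization of degree prime to $p$ makes this a representation into $\mathrm{GSp}_4(\mathbf Z_p)$ with multiplier $\nu=\varepsilon^{-1}$. We write $\mathrm{ad}^0$ for the adjoint action of $\bar\rho$ on $\mathfrak{sp}_4$.

Let $\Gamma_p\subset\mathrm{GSp}_4(\mathbf F_p)$ be the stabilizer of an unordered pair of orthogonal nondegenerate planes:
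$$\Gamma_p=\{(g_1,g_2)\in\mathrm{GL}_2(\mathbf F_p)^2:\det g_1=\det g_2\}\rtimes\mathbf Z/2.$$

**Definition 2.1.1.**

* $\bar\rho$ is *large* if its image contains a conjugate of $\Gamma_p$.
* $\bar\rho$ is *unobstructed* at $v\nmid p$ if $H^0(F_v,\mathrm{ad}^0(1))=0$.
* $A$ is *generic* at $v\mid p$ if it has good ordinary reduction and its unit roots $\alpha_v,\beta_v$ make $(\alpha_v-\beta_v)(\alpha_v^2-1)(\beta_v^2-1)(\alpha_v\beta_v-1)$ a unit.

A cuspidal representation $\Pi$ of $\mathrm{GL}_4(\mathbf A_F)$ is *symplectic with multiplier $\eta$* if the partial $L$-function $L(s,\Pi,\wedge^2\otimes\eta^{-1})$ has a pole at $s=1$. We omit $\eta$ when it is trivial. Let $\phi=\mathrm{Ind}_{W_{\mathbf C}}^{W_{\mathbf R}}(z/|z|)$, the parameter of the discrete series of weight two.

**Definition 2.1.2.** An abelian surface $A$ over a totally real field $F$ is *modular* if there is a symplectic cuspidal $\Pi$, with all archimedean parameters equal to $\phi\oplus\phi$, such that for almost all $w$
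$$\mathrm{WD}(\rho_{A,\ell}|_{G_{F_w}})^{F\text{-ss}}\cong\mathrm{rec}(\Pi_w|\det|^{-1/2}).\tag{2.1.3}$$

### 2.2. Arthur's classification and Galois representations

Let $G=\mathrm{PGSp}_4=\mathrm{SO}_5$ over a totally real field $F$.

**Theorem 2.2.1** ([Ar, Thm. 1.5.2], [GT]). *Every discrete automorphic representation of $G$ has a parameter $\boxplus_i\mu_i\boxtimes\mathrm{Sym}^{n_i-1}$, with $\mu_i$ unitary cuspidal, which determines its infinitesimal character and almost all its Satake parameters. If the parameter is a symplectic cuspidal $\Pi$, then every restricted tensor product of members of the local packets of $\Pi$ occurs, with multiplicity one, and nothing else does. The same holds for $\mathrm{GSp}_4$ with central character $\eta$ when $\Pi$ has multiplier $\eta$.*

The packet of $\phi\oplus\phi$ consists of a holomorphic limit of discrete series $\pi^H$, of weight two, and a generic one $\pi^W$.

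**Theorem 2.2.2** ([Mo, Thms. 3.5 and 4.14]). *Let $\pi$ be a cuspidal representation of $\mathrm{GSp}_4(\mathbf A_F)$, holomorphic of parallel weight $k\ge2$, with central character of finite order. If $k=2$, assume that its parameter is cuspidal on $\mathrm{GL}_4$. There is a semisimple $r_\pi:G_F\to\mathrm{GL}_4(\overline{\mathbf Q}_\ell)$ such that, for $w\nmid\ell$,*
$$\mathrm{WD}(r_\pi|_{G_{F_w}})^{\rm ss}\cong\mathrm{rec}(\pi_w|\nu|^{3/2-k})^{\rm ss}.$$
*If $k\ge3$ and $\pi$ is unramified at $v\mid\ell$, then $r_\pi|_{G_{F_v}}$ is crystalline with Hodge–Tate weights $0,k-2,k-1,2k-3$, and the same formula holds at $v$.*

The constant terms of a holomorphic form along the Klingen parabolic are Hilbert modular forms of the same weight, and they vanish only for cusp forms. So every eigensystem in the quotient of the holomorphic forms by the cusp forms belongs to a reducible Galois representation.

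**Lemma 2.2.3.** *Let $A/F$ be an abelian surface.*

1. *If $A$ is modular, then (2.1.3) holds for all $w\nmid\ell$.*
2. *If $\rho_{A,p}$ is absolutely irreducible and matches a holomorphic eigenform of weight two on $G$ at almost all places, then $A$ is modular.*
3. *Let $F'/F$ be solvable and totally real. If $A_{F'}$ is modular and $\rho_{A,p}|_{G_{F'}}$ is absolutely irreducible, then $A$ is modular.*

*Proof.* (1) Apply Theorem 2.2.2 to a holomorphic member of the packet of $\Pi$. The two sides of (2.1.3) then have the same semisimplification. Each side $r$ satisfies $\mathrm{Hom}_{\rm WD}(r,r(1))=0$: the left side is pure, and $\Pi_w$ is unitary and generic. This condition says that the monodromy operator lies in an open orbit of the centralizer of the Weil group, acting on the vector space of possible monodromy operators. There is only one open orbit.

(2) The form is cuspidal, by the remark before the lemma. Its Satake parameters have absolute value one, so every $n_i=1$. The $\mu_i$ are algebraic, hence tempered at infinity [Cl, Lem. 4.9]. Their archimedean parameters are therefore sums of copies of $\phi$. If there were two of them, both would be Hilbert modular forms of weight two, and $\rho_{A,p}$ would be reducible.

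(3) We may assume that $F'/F$ is cyclic of prime degree. The representation $\Pi'$ attached to $A_{F'}$ is Galois invariant, so it is the base change of a cuspidal $\Pi$ [AC]. We have $L(s,\Pi',\wedge^2)=\prod_\eta L(s,\Pi,\wedge^2\otimes\eta^{-1})$, where $\eta$ runs over the characters of $\mathrm{Gal}(F'/F)$. Hence $\Pi$ is symplectic with some such multiplier $\eta$.

Theorems 2.2.1 and 2.2.2 attach to $\Pi$ a Galois representation that agrees with $\rho_{A,p}$ on $G_{F'}$. After twisting $\Pi$ by a character of $\mathrm{Gal}(F'/F)$, it equals $\rho_{A,p}$. Then $\Pi\cong\Pi^\vee\cong\Pi\otimes\eta^{-1}$. Since $\Pi'$ is cuspidal, $\eta=1$. ∎

## 3. Shimura varieties

Until the end of §5 we assume the hypotheses of Theorem 1.1.3, so that $d\ge2$. Let $\Pi$ be attached to $B$. Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbf Q_p$, with residue field $\mathbf F$.

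Choose a place $v_0\nmid p$ of good reduction at which $\bar\rho(\mathrm{Frob}_{v_0})$ is a scalar whose square is not $1$. Then $\bar\rho$ is unobstructed at $v_0$. Let $S$ consist of $v_0$ and the bad places of $A$ and $B$, and let $S_p$ be the set of places above $p$.

### 3.1. Integral models

We consider levels $K=\prod K_w\subset G(\mathbf A_F^\infty)$ that are hyperspecial at $p$. We require $K_{v_0}$ to be so small that it is neat and lifts to $\mathrm{Sp}_4(F_{v_0})$.

Let $Y_K/\mathcal O$ be the smooth integral model [Ki] of the Shimura variety of $\mathrm{Res}_{F/\mathbf Q}G$, without compactification. For even $k$, let $\omega^k$ be the line bundle of forms of parallel weight $k$. The group $G(\mathbf A_F^{\infty,p})$ acts on the tower of pairs $(Y_K,\omega^k)$. The transition maps are finite étale, and Galois with group $K/K'$ when $K'$ is normal in $K$. Thus the Hecke algebras away from $p$ act on all cohomology groups.

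A form $f$ has Fourier coefficients $a(f;T,g)$, indexed by $p$-integral $T\in\mathrm{Sym}_2(F)$ and $g\in G(\mathbf A_F^{\infty,p})$. Let $\mathcal F$ be the module of all $\mathcal O^{\rm nr}$-valued functions of $(T,g)$. The Hecke operators away from $p$ act on it by right translation in $g$.

**Proposition 3.1.1.**

1. *For $i\le2$, $H^i(Y_K,\omega^k)$ is finitely generated. Over $\mathbf C$ it is the cohomology of the canonical extension to a toroidal compactification.*
2. *The map $H^0(Y_K,\omega^k/p^n)\to\mathcal F/p^n$ is injective.*
3. *There is a $G(\mathbf A_F^{\infty,p})$-invariant section $\mathrm{Ha}_n$ of $\omega^{(p-1)p^{n-1}}/p^n$, all of whose Fourier expansions are $1$.*
4. *For $k$ large, $H^0(Y_K,\omega^k)\to H^0(Y_K,\omega^k/p^n)$ is surjective.*

*Proof.* We reduce to the PEL case, where these facts are standard. A component of $Y_K(\mathbf C)$ is a quotient of $d$ copies of the Siegel half space by a group $\Gamma\subset G(F)$. The kernel $\Gamma'$ of $\nu:\Gamma\to F^\times/F^{\times2}$ lifts to a neat congruence subgroup of $\mathrm{Sp}_4(F)$. By the construction in [Ki, §3.4], over $\mathcal O^{\rm nr}$ our component is the quotient of a component of a smooth PEL moduli space by a free action of the finite $2$-group $\Gamma/\Gamma'$.

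This group acts by prime-to-$p$ isogenies, rescaling the polarization by $p$-adic units $x\in F^\times$. The descent datum on $\omega^k$ involves the factor $N(x)^k$. It is $1$ modulo $p$ for $k=p-1$, so the Hasse invariant descends. Since $p$ is odd, taking invariants under $\Gamma/\Gamma'$ is exact.

In the PEL case, (1) is the higher Koecher principle [La2], since the boundary of the minimal compactification has codimension $2d\ge4$. Part (2) is the $q$-expansion principle [La1, §7.1.2]. For (3), take $p^{n-1}$-th powers of local lifts of the Hasse invariant.

For (4), sections modulo $p^n$ extend to a toroidal compactification by Koecher's principle. They descend to the minimal compactification, whose formation commutes with reduction at neat level [La1, Prop. 7.2.4.3]. (Concretely, invariant Fourier–Jacobi series lift. At the zero-dimensional cusps the discrete group permutes monomials up to roots of unity of order prime to $p$, and at the other cusps it permutes the non-constant terms freely.) Serre vanishing gives (4). ∎

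### 3.2. Cohomology and automorphic representations

Fix $K$, hyperspecial outside $S$, such that some member of the packet of $\Pi$ has $K$-fixed vectors. This is possible by Lemma 2.2.3(1).

**Proposition 3.2.1.** *There is a prime-to-$p$ Hecke operator $t$ of level $K$, with coefficients in $\mathcal O$, such that:*

1. *$t$ has rank one on $H^0(Y_K,\omega^2)[1/p]$. Its image is spanned by an integral form $f_0$ in the packet of $\Pi$, and $tf_0\neq0$.*
2. *$t$ has rank $d$ on $H^1(Y_K,\omega^2)[1/p]$.*

*Proof.* Let $\mathcal A$ be the space of automorphic forms on $G$. By Proposition 3.1.1(1) and the main theorem of [Su], there are Hecke-equivariant isomorphisms
$$H^i(Y_K,\omega^2)\otimes\mathbf C\cong H^i(\mathfrak p_h,K_h;\mathcal A^K\otimes V)\qquad(i=0,1).$$
Here $(\mathfrak p_h,K_h)$ is the usual pair attached to the Shimura datum, and $V$ is the character defining $\omega^2$.

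Consider the generalized eigenspace of $\mathcal A^K$ for the unramified eigenvalues of $\Pi$. By Langlands' theory of cuspidal support, each eigensystem in the complement of the cusp forms is induced from a proper Levi subgroup. It therefore belongs to a non-cuspidal isobaric representation of $\mathrm{GL}_4$. By the strong multiplicity one theorem of Jacquet and Shalika, our eigenspace is cuspidal and consists of forms with parameter $\Pi$. Theorem 2.2.1 describes it.

At a real place, $\pi^H$ contributes one dimension to the cohomology in degree $0$, and $\pi^W$ contributes one dimension in degree $1$. Neither contributes in any other degree [BHR, Thm. 3.2.1]. By the Künneth formula, the $\Pi$-parts of $H^0$ and $H^1$ are
$$\bigoplus_{\pi^\infty}(\pi^\infty)^K\qquad\text{and}\qquad\bigoplus_{\pi^\infty}\big((\pi^\infty)^K\big)^{\oplus d},$$
where $\pi^\infty$ runs over the finite parts of the members of the packet.

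The nonzero $(\pi^\infty)^K$ are pairwise non-isomorphic simple modules for the prime-to-$p$ Hecke algebra. By the density theorem, some element acts on their sum as a projector of rank one. Multiply it by an unramified operator that projects $H^0\oplus H^1$ onto its $\Pi$-part, and clear denominators. ∎

## 4. Doubling

### 4.1. Galois representations at Taylor–Wiles level

A *Taylor–Wiles set* is a finite set $Q$ of places $w$ such that $q_w\equiv1\pmod p$ and $\bar\rho(\mathrm{Frob}_w)$ has distinct eigenvalues. We require $Q$ to avoid $S$, $S_p$ and the finitely many places involved in $t$.

Let $R_Q$ be the universal ring for deformations of $\bar\rho$ that have multiplier $\varepsilon^{-1}$ and are unramified outside $S\cup S_p\cup Q$. We impose no other local condition. Since $\mathrm{ad}^0$ is a direct summand of $\mathfrak{gl}_4$, the ring $R_Q$ is topologically generated by traces of Frobenius elements.

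Let $T\subset G$ be the diagonal torus, and let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{w\in Q}T(\mathbf F_{q_w})$. Let $K_0(Q)\subset K$ be Iwahori at $Q$, and put $K_1(Q)=\ker(K_0(Q)\to\Delta_Q)$.

For $w\in Q$, diagonalize $\bar\rho(\mathrm{Frob}_w)\in\mathrm{Sp}_4(\mathbf F)$. By duality this gives an unramified character $\bar\chi_w$ of $T(F_w)$, with trivial stabilizer in the Weyl group $W$. As usual, the universal deformation restricted to $G_{F_w}$ is a sum of characters. Its restriction to inertia defines a map $\mathcal O[\Delta_Q]\to R_Q$, and the augmentation ideal $\mathfrak a$ maps to zero in $R_\emptyset$.

Let $\mathfrak m$ be the maximal ideal attached to $\bar\rho$ in the unramified Hecke algebra. The operators $[K_1(Q)\tau K_1(Q)]$, for $\tau\in T(F_w)$ dominant and $w\in Q$, generate a commutative algebra. Let $\mathfrak n$ be its maximal ideal defined by the $\bar\chi_w$. Put $\omega^2_\infty=\omega^2\otimes\mathbf Q_p/\mathbf Z_p$, and
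$$V_Q=H^0(Y_{K_1(Q)},\omega^2_\infty)_{\mathfrak m,\mathfrak n},\qquad M_Q=V_Q^\vee,\qquad \mathcal M_k=H^0(Y_{K_1(Q)},\omega^k)_{\mathfrak m,\mathfrak n},$$
where $\vee$ denotes the Pontryagin dual.

Given $n$, choose a large $k\ge n+2$ with $k\equiv2\pmod{(p-1)p^{n-1}}$. Multiplication by a power of $\mathrm{Ha}_n$ gives a Hecke-equivariant injection that preserves Fourier expansions:
$$V_Q[p^n]\hookrightarrow\mathcal M_k/p^n.\tag{4.1.1}$$

**Proposition 4.1.2.** *The ring $R_Q$ acts on $\mathcal M_k$ and on $V_Q$, compatibly with (4.1.1). Characteristic polynomials of Frobenius act as Hecke polynomials, and $\Delta_Q$ acts through $R_Q$.*

*Proof.* Since $\bar\rho$ is irreducible, $\mathcal M_k$ consists of cusp forms. Its unramified Hecke algebra $\mathbf T_k$ is therefore reduced. For each $\pi$ contributing to it, put $\rho_\pi=r_\pi\otimes\varepsilon^{k-2}$. This lifts $\bar\rho$ and corresponds to $\mathrm{rec}(\pi_w|\nu|^{-1/2})$, a formula independent of $k$.

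By Carayol's lemma the $\rho_\pi$ come from one representation over $\mathbf T_k$. It preserves a perfect pairing with multiplier $\varepsilon^{-1}$, which is alternating because it is so residually. This gives a map $R_Q\to\mathbf T_k$.

Let $w\in Q$. The Hecke operators at $w$ act through the Jacquet module of $\pi_w$ [Ca, §4]. So $\pi_w$ is a constituent of a principal series whose character $\chi$, suitably normalized, lifts $\bar\chi_w$. No other Weyl conjugate of $\chi$ lifts $\bar\chi_w$, so the diamond operators at $w$ act on the $\mathfrak n$-part through $\chi$. Theorem 2.2.2 identifies $\rho_\pi|_{I_w}$ with the dual of $\chi|_{T(\mathcal O_{F_w})}$. This proves the assertion about $\Delta_Q$.

Finally, $R_Q$ is generated by elements that act as Hecke operators. It therefore preserves the image of (4.1.1), and the resulting action does not depend on $k$. ∎

This proof and the Chebotarev theorem also show that omitting finitely many places from the Hecke algebra does not change the localization at $\mathfrak m$.

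Put $D=H^1(Y_K,\omega^2_\infty)^\vee$. By Propositions 3.1.1(1) and 3.2.1, this is a finitely generated $\mathcal O$-module on which $t$ has rank $d$. It does not depend on $Q$.

**Lemma 4.1.3.** *There are an isomorphism $M_Q/\mathfrak a\cong M_\emptyset$ of $R_Q[t]$-modules and a surjection $D\to\mathrm{Tor}_1^{\mathcal O[\Delta_Q]}(M_Q,\mathcal O)$ of $\mathcal O[t]$-modules.*

*Proof.* The index $[K:K_0(Q)]\equiv8^{\#Q}$ is prime to $p$. So level $K$ is cut out of level $K_0(Q)$ by an idempotent $e$.

We argue as in [KT, §5]. Since $q_w=1$ in $\mathbf F$, the Iwahori Hecke algebra at $w$ over $\mathbf F$ is the group algebra of $X_*(T)\rtimes W$, and the factor of $e$ at $w$ is the average over $W$. In a finite module for this algebra, $W$ permutes freely the localizations at the conjugates of $\bar\chi_w$. Hence $e$ maps the $\bar\chi_w$-part isomorphically onto the spherical part with the corresponding Satake parameter. Both functors are exact, so the same holds for unions of finite modules over $\mathcal O$.

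It follows that
$$e:H^i(Y_{K_0(Q)},\omega^2_\infty)_{\mathfrak n}\to H^i(Y_K,\omega^2_\infty)$$
is injective for $i=0,1$, and that it induces $V_Q^{\Delta_Q}\cong V_\emptyset$.

The Hecke correspondences at level $K_1(Q)$ are $\Delta_Q$-equivariant lifts of those at level $K_0(Q)$. The Hochschild–Serre sequence therefore embeds $H^1(\Delta_Q,V_Q)$ in $H^1(Y_{K_0(Q)},\omega^2_\infty)_{\mathfrak n}$. Now dualize. ∎

### 4.2. Two unramified lines

For $v\mid p$, choose a lift $\sigma_v$ of $\mathrm{Frob}_v$ with $\bar\varepsilon(\sigma_v)=1$. The residual unit roots $\bar\alpha_v,\bar\beta_v$ are the same for $A$ and $B$. The eigenvalues $\bar\alpha_v^{\pm1},\bar\beta_v^{\pm1}$ of $\bar\rho(\sigma_v)$ are distinct.

We use $\xi$ to denote a place $v\mid p$ together with one of $\bar\alpha_v,\bar\beta_v$. Let $P_\xi$ be the projector onto the eigenline of $\rho^{\rm univ}(\sigma_v)$ whose eigenvalue lifts $\xi$. Let $J_\xi\subset R_Q$ be the ideal generated by the entries of
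$$(\rho^{\rm univ}(\gamma)-1)P_\xi,\qquad\gamma\in I_v.$$
Since $A$ is ordinary, the point $\rho_{A,p}:R_Q\to\mathcal O$ kills every $J_\xi$.

Evaluation at $f_0$ defines a linear form $M_Q\to M_\emptyset\to\mathcal O$, which we also denote by $f_0$.

**Proposition 4.2.1.** *There is a constant $c$ with the following property. For every $Q$, every $\xi$ and every $n\ge c$, there is an element $m_\xi\in M_Q/p^n$ with $J_\xi m_\xi=0$ and $f_0(m_\xi)\not\equiv0\pmod{p^c}$.*

*Proof.* Choose a totally positive $x\in F$ that is a uniformizer at $v$ and a unit at the other places above $p$. Put $z=\mathrm{diag}(x,x,1,1)$. For a lift $\tilde\xi\in\mathcal O$ of $\xi$, put
$$e_\xi(X)=1-\lim_j(X-\tilde\xi)^{j!}.$$
For an endomorphism $X$ of a finitely generated $\mathcal O$-module, this is the projector onto the part where $X$ is residually $\xi$.

*Step 1: the stabilization of $f_0$ is nonzero.* In weight two, consider the operator at $v$
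$$U=q_v^{-1}\sum_{b\in\mathrm{Sym}_2(\mathcal O_F/v)}\begin{pmatrix}x&b\\0&1\end{pmatrix}.$$
On Fourier expansions it is given by
$$(Ua)(T,g)=(q_v/Nx)^2\,a(xT,z^{-1}g).$$
So $U$ acts on $\mathcal F$ and commutes with right translations.

By Lemma 2.2.3(1), the local component $\pi_v$ of $f_0$ is an irreducible tempered unramified principal series. Its Siegel parahoric invariants map isomorphically onto the spherical vectors of its Jacquet module for the Siegel parabolic $P=MN$. Under this map $U$ becomes a multiple of the central element $z\in M$ [Ca, §4], with eigenvalues $\alpha_v,\beta_v,q_v/\beta_v,q_v/\alpha_v$.

Since $G(F_v)=P(F_v)K_v$, the spherical vector generates the Jacquet module under $M$. It therefore has a nonzero component in each generalized eigenspace of $z$. Thus $e_\xi(U)f_0\ne0$. Choose $c$ so that $e_\xi(U)f_0\notin p^c\mathcal F$ for every $\xi$.

*Step 2: comparison with weight $k$.* Let $T_v=q_v^{k-3}[K_vzK_v]$, acting in weight $k$. The double coset has $q_v^3+(q_v^2+q_v)+1$ block upper triangular representatives, of three types. They give the usual formula
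$$(T_va)(T,g)=(q_v/Nx)^k\,a(xT,z^{-1}g)+q_v^{k-2}(\cdots)+q_v^{2k-3}(\cdots),$$
where the omitted terms are integral combinations of coefficients of $a$. By Proposition 3.1.1(2), $T_v$ preserves $\mathcal M_k$. By the choice of $k$, it agrees with $U$ modulo $p^n$.

*Step 3: $J_\xi$ kills $e_\xi(T_v)\mathcal M_k/p^n$.* Let $\pi$ contribute to $e_\xi(T_v)\mathcal M_k$. The trace of the linearized crystalline Frobenius of $r_\pi|_{G_{F_v}}$ is the eigenvalue of $T_v$, which is a unit lifting $\xi$. The smallest Hodge–Tate weight is $0$, with multiplicity one. By weak admissibility, exactly one Frobenius eigenvalue is a unit. It lifts $\xi$, and it corresponds to an unramified line in $r_\pi|_{G_{F_v}}$.

This line is the image of $P_\xi$. Hence the entries of $(\rho^{\rm univ}(\gamma)-\varepsilon^{k-2}(\gamma))P_\xi$ kill $e_\xi(T_v)\mathcal M_k$ for $\gamma\in I_v$. The claim follows because $\varepsilon^{k-2}\equiv1\pmod{p^n}$.

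*Step 4: the element $m_\xi$.* Compose (4.1.1) with $e_\xi(T_v)$ to obtain an $R_Q$-linear map
$$\Theta:V_Q[p^n]\to e_\xi(T_v)\mathcal M_k/p^n.$$
By the proof of Lemma 4.1.3, there is an $f_Q\in V_Q[p^n]^{\Delta_Q}$ with $ef_Q=f_0\bmod p^n$. On Fourier expansions, $\Theta$ equals $1-(U-\tilde\xi)^{j!}$ for large $j$, and this commutes with $e$. So $e\Theta(f_Q)=e_\xi(U)f_0$ in $\mathcal F/p^n$, and $\Theta(f_Q)$ is not divisible by $p^c$.

The target of $\Theta$ is free over $\mathcal O/p^n$. Take $m_\xi\in\mathrm{Hom}(V_Q[p^n],\mathcal O/p^n)=M_Q/p^n$ to be a suitable coordinate of $\Theta$. ∎

## 5. The Taylor–Wiles method

### 5.1. Taylor–Wiles primes

**Lemma 5.1.1.** *There are integers $r\ge d$ and $h$ with the following property. Put $g=2r-d$ and*
$$R_\infty=\mathcal O[[x_1,\dots,x_g,\ (y_{\xi,1},\dots,y_{\xi,h})_\xi]].$$
*For every $N$ there are a Taylor–Wiles set $Q_N$ of $r$ places, each with $q_w\equiv1\pmod{p^N}$, and a surjection $R_\infty\to R_{Q_N}$ sending each $y_{\xi,j}$ into $J_\xi$.*

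*Proof.* Let $H=\Gamma_p\cap\mathrm{Sp}_4(\mathbf F_p)=\mathrm{SL}_2(\mathbf F_p)\wr\mathbf Z/2$. It has no quotient of order $p$, so it lies in $\bar\rho(G_{F(\zeta_{p^N})})$. Under $H$,
$$\mathrm{ad}^0=(\mathfrak{sl}_2\oplus\mathfrak{sl}_2)\oplus(\mathrm{std}\otimes\mathrm{std})$$
is a sum of two non-isomorphic absolutely irreducible modules.

Choose $b\in\mathbf F_p^\times$ with $b^2\ne1$. Let $u\in H$ exchange the two planes, with $u^2=\mathrm{diag}(b,b^{-1})$ on each. Its eigenvalues $\pm b^{\pm1/2}$ are distinct, so it fixes a plane in $\mathrm{ad}^0$. It fixes exactly a line in the first summand, and hence a line in the second.

Let $F_N=F(\bar\rho,\zeta_{p^N})$. A scalar of $\Gamma_p$ whose square is not $1$ gives a central element of $\mathrm{Gal}(F_N/F)$ that acts on $\mathrm{ad}^0(1)$ by a nontrivial scalar. So $H^i(F_N/F,\mathrm{ad}^0(1))=0$ for all $i$.

A nonzero class $\kappa\in H^1(G_{F,S\cup S_p},\mathrm{ad}^0(1))$ is therefore nonzero on $G_{F_N}$. The span of $\kappa(G_{F_N})$ contains one of the two summands, so it is not contained in $(u-1)\mathrm{ad}^0$. Hence some $\sigma\in G_{F(\zeta_{p^N})}$ has $\bar\rho(\sigma)=u$ and $\kappa(\sigma)\notin(u-1)\mathrm{ad}^0$. Take $r\ge d$ to be at least the dimension of this $H^1$. By Chebotarev, we can choose $Q_N$ so that no nonzero $\kappa$ is trivial at every place of $Q_N$.

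The relative tangent space of $R_{Q_N}/\sum_\xi J_\xi$ is a Selmer group with no conditions at $S\cup Q_N$ and with conditions $L_v$ at $v\mid p$. Its dual Selmer group vanishes by the choice of $Q_N$.

To bound $L_v$, consider a first order lift satisfying the two conditions at $v$. It preserves an unramified plane, which is Lagrangian because $\bar\varepsilon$ is ramified. There are $3$ parameters for the plane, and $4$ for the action of Frobenius on it. The remaining choices form a torsor, possibly empty, under $Z^1(F_v,(\mathrm{Sym}^2\bar\rho^{I_v})(1))$. By genericity the corresponding $H^2$ vanishes, so this space has dimension $3+3[F_v:\mathbf Q_p]$. It follows that
$$\dim L_v-h^0(F_v,\mathrm{ad}^0)\le3[F_v:\mathbf Q_p].$$

In the Greenberg–Wiles formula, each real place contributes $-4$, each place of $S$ contributes $0$, and each place of $Q_N$ contributes $2$. The Selmer group thus has dimension at most $3d-4d+2r=g$.

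Send the $x_i$ to lifts of generators of $R_{Q_N}/\sum J_\xi$. The relative cotangent space of $R_{Q_N}$ has dimension at most $h:=g+\sum_{v\mid p}h^1(F_v,\mathrm{ad}^0)$. Send the $y_{\xi,j}$ to elements of $J_\xi$ that span its image in that space. ∎

### 5.2. The main modularity lifting theorem

*Proof of Theorem 1.1.3.* *Step 1: patching.* Let $\Lambda=\mathcal O[[\mathbf Z_p^{2r}]]$, with maximal ideal $\mathfrak m_\Lambda$ and augmentation ideal $\mathfrak a$. Write $M_N$ and $\Delta_N$ for $M_{Q_N}$ and $\Delta_{Q_N}$. Choose surjections $\mathbf Z_p^{2r}\to\Delta_N$, and lift the resulting maps $\Lambda\to R_{Q_N}$ to $R_\infty$.

For each $j$, the modules $M_N/\mathfrak m_\Lambda^j$ have bounded order, by Lemma 4.1.3. Take limits in $N$ along a nonprincipal ultrafilter, and then the inverse limit in $j$. We obtain:

* a finitely generated $\Lambda$-module $M_\infty$, with commuting actions of $R_\infty$ and $t$;
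* a map $\Lambda\to R_\infty$ through which $\Lambda$ acts;
* a surjection $R_\infty\to R_\emptyset$ that kills $\mathfrak a$ and sends $y_{\xi,j}$ into $J_\xi$, and a compatible isomorphism $M_\infty/\mathfrak a\cong M_\emptyset$;
* elements $m_\xi\in M_\infty$ with $y_{\xi,j}m_\xi=0$ for all $j$ and $f_0(m_\xi)\ne0$.

The last item comes from Proposition 4.2.1 with $n=N$, and uses that $c$ is independent of $N$. For each $j$ there are arbitrarily large $N$ with $M_\infty/\mathfrak m_\Lambda^j\cong M_N/\mathfrak m_\Lambda^j$ as $\Lambda[t]$-modules.

*Step 2: $t$ has rank at most $d$ on $\mathrm{Tor}_1^\Lambda(M_\infty,\mathcal O)$.* Let $\mathfrak b=(\mathfrak a,p^n)$. For a module $M=P/Z$ with $P$ finite free,
$$\mathrm{Tor}_1(M,\mathcal O/p^n)=(Z\cap\mathfrak bP)/\mathfrak bZ.$$
Reducing the ring and the module modulo $\mathfrak m_\Lambda^j\subset\mathfrak b$ replaces the denominator by $\mathfrak bZ+(Z\cap\mathfrak m_\Lambda^jP)$. The induced map on $\mathrm{Tor}_1$ is therefore surjective. By the Artin–Rees lemma it is bijective for large $j$.

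Apply the bijectivity to $M_\infty$ over $\Lambda$, and the surjectivity to $M_N$ over $\mathcal O[\Delta_N]$ for a suitable large $N$. We find that $\mathrm{Tor}_1^\Lambda(M_\infty,\mathcal O/p^n)$ is a $t$-equivariant quotient of $\mathrm{Tor}_1^{\mathcal O[\Delta_N]}(M_N,\mathcal O/p^n)$. Lemma 4.1.3 gives an exact sequence
$$D/p^n\to\mathrm{Tor}_1^{\mathcal O[\Delta_N]}(M_N,\mathcal O/p^n)\to M_\emptyset[p^n]\to0.$$
So the image of $t$ on $\mathrm{Tor}_1^\Lambda(M_\infty,\mathcal O/p^n)$ has length at most $d\cdot\mathrm{length}(\mathcal O/p^n)+C$, with $C$ independent of $n$. This group contains $\mathrm{Tor}_1^\Lambda(M_\infty,\mathcal O)/p^n$. Letting $n\to\infty$ proves the claim.

*Step 3: Krull's theorem.* Let $\widehat\Lambda$ be the completion of the localization $\Lambda_{\mathfrak a}$. It is a regular local ring of dimension $2r$ with residue field $\mathcal O[1/p]$. By Hensel's lemma, $M_\infty\otimes_\Lambda\widehat\Lambda$ splits into a summand $M'$ on which $t$ is invertible and a summand on which $t$ is residually nilpotent. Both are stable under $R_\infty$.

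By Proposition 3.2.1(1), $M'/\mathfrak a$ is one-dimensional. By Step 2, $\mathrm{Tor}_1^{\widehat\Lambda}(M',\mathcal O[1/p])$ has dimension at most $d$. Hence
$$M'\cong\widehat\Lambda/(a_1,\dots,a_d)$$
for some nonunits $a_i$. Krull's height theorem gives $\dim M'\ge2r-d=g$.

Since $f_0$ is an eigenvector of $t$ with nonzero eigenvalue and $f_0(m_\xi)\ne0$, the projection of $m_\xi$ to $M'$ is nonzero modulo $\mathfrak a$. It therefore generates $M'$. So $y_{\xi,j}$ kills $M'$, for every $\xi$ and $j$.

*Step 4: conclusion.* Let $\overline M$ be the quotient of $M_\infty$ by all the $y_{\xi,j}$. By Step 3, $M'$ is a quotient of $\overline M\otimes_\Lambda\widehat\Lambda$. Hence
$$\dim_\Lambda\overline M\ge g+\dim\Lambda/\mathfrak a=g+1.$$
The module $\overline M$ is finite over $\Lambda$, which acts through $R_\infty$. So it has the same dimension over $R_\infty/(y_{\xi,j})=\mathcal O[[x_1,\dots,x_g]]$. That ring is a domain of dimension $g+1$, so $\overline M$ is supported on its whole spectrum.

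The point $R_\infty\to R_\emptyset\to\mathcal O$ defined by $\rho_{A,p}$ kills the $y_{\xi,j}$, so it lies in the support of $M_\infty$. It also kills $\mathfrak a$, so it lies in the support of $M_\emptyset$. Thus $H^0(Y_K,\omega^2)[1/p]$ contains an eigenform with the eigenvalues of $A$. Lemma 2.2.3(2) shows that $A$ is modular. ∎

## 6. Potential modularity of abelian surfaces

### 6.1. Points with potentially good reduction

We use the following form of Moret-Bailly's theorem.

**Theorem 6.1.1** ([BLGGT, Prop. 3.1.1]). *Let $F/F_0$ and $F^{\rm avoid}/F$ be finite Galois extensions of number fields. Let $\Sigma$ be the set of places of $F$ above a finite set of places of $F_0$. Let $L_v/F_v$, for $v\in\Sigma$, be finite Galois extensions, compatible under conjugation over $F_0$. Let $Z/F$ be a smooth geometrically connected variety, and let $\Omega_v\subset Z(L_v)$ be nonempty, open and Galois stable.*

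*Then there are a finite extension $F'/F$, Galois over $F_0$ and linearly disjoint from $F^{\rm avoid}$, and a point of $Z(F')$, such that at each $w\mid v\in\Sigma$ we have $F'_w\cong L_v$ and the point lies in $\Omega_v$.*

**Proposition 6.1.2.** *Suppose that every $L_v=F_v$. Let $Z$ be the moduli space of principally polarized abelian surfaces $B$ with a symplectic isomorphism from $B[n]$ to a given Galois module, where $n\ge3$. Then the point can be chosen so that $B$ has potentially good reduction at every finite place not above $\Sigma$.*

*Proof.* A first application of Theorem 6.1.1 gives a closed point $y_0\in Z$ with an $F_v$-point in $\Omega_v$ for every $v\in\Sigma$. Let $y_1$ be a closed point whose surface is the square of a CM elliptic curve. This surface has potentially good reduction everywhere.

The Satake compactification of $Z$ is a projective threefold over $F$ whose boundary is a curve. Cut it by two general hypersurfaces of large degree through $y_0$ and $y_1$. By Bertini's theorem, the result is a smooth, projective, geometrically connected curve $C$ that misses the boundary.

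The abelian scheme over $C$ extends to a proper model of $C$ over $\mathcal O_F[1/N]$ for some integer $N$. So every point of $C$ has good reduction away from $N$.

At the finitely many places $v\mid N$ outside $\Sigma$, let $L_v$ be the completion of the Galois closure of $F(y_1)$ over $F_0$. Let $\Omega_v\subset C(L_v)$ be the set of points with potentially good reduction. It is open and Galois stable, and it contains $y_1$. For $v\in\Sigma$ use $\Omega_v\cap C(F_v)$, which is nonempty thanks to $y_0$. Now apply Theorem 6.1.1 to $C$. ∎

### 6.2. Abelian surfaces

**Lemma 6.2.1.** *Let $A'$ be a principally polarized abelian surface with split semistable bad reduction over a finite extension $F_v$ of some $\mathbf Q_{\ell_0}$. For all large primes $\ell$, there are elliptic curves $E_1,E_2$ over $F_v$ and a symplectic isomorphism $A'[\ell]\cong E_1[\ell]\oplus E_2[\ell]$. Moreover $A'[\ell]$ is unobstructed.*

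*Proof.* For large $\ell$, the valuation identifies $F_v^\times/F_v^{\times\ell}$ with $\mathbf F_\ell$, and the monodromy pairing is nondegenerate modulo $\ell$.

If the toric rank is two, uniformization shows that $A'[\ell]$ is determined by the monodromy pairing modulo $\ell$. Diagonalize this form, and take Tate curves whose parameters have the diagonal entries as valuations.

If the toric rank is one, let $E_2$ lift the abelian part of the special fibre. For large $\ell$ its Frobenius eigenvalues differ from $1$ and $q_v$ modulo $\ell$. So $A'[\ell]$ is the orthogonal sum of $E_2[\ell]$ and a ramified extension of $\mathbf F_\ell$ by $\mu_\ell$. The latter is the $\ell$-torsion of a Tate curve.

It remains to see that $\mathrm{Hom}_{G_{F_v}}(E_i[\ell],E_j[\ell](1))=0$. If either curve has good reduction, the two sides have no common Frobenius eigenvalue for large $\ell$, by the Weil bounds. If both are Tate curves, the two sides are not isomorphic. The only one-dimensional quotient of the source is trivial, while the only line in the target is $\mu_\ell^{\otimes2}$. ∎

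Following [BCGP1], call $A/F_0$ *challenging* if $\mathrm{End}(A_{\overline{F}_0})\otimes\mathbf R$ is either $\mathbf R$, or $\mathbf R\times\mathbf R$ with nontrivial Galois action.

**Lemma 6.2.2.** *Let $A/F_0$ be challenging, and let $L'$ be a number field. There are infinitely many primes $p$, split completely in $L'$, such that $\bar\rho_{A,p}$ is large and $A$ is generic at all $v\mid p$.*

*Proof.* We use the big image theorems of Serre and Ribet; see [Se1, Thm. 6], [Se2], [Ri] and [Lo]. Let $p$ be large and split in the endomorphism algebra. In the first case the image of $\rho_{A,p}$ is $\mathrm{GSp}_4(\mathbf Z_p)$. In the second case, over the quadratic field of definition of the endomorphisms, it is the group of pairs in $\mathrm{GL}_2(\mathbf Z_p)^2$ with equal determinants. The other Galois elements exchange the two planes. In both cases $\bar\rho_{A,p}$ is large.

Enlarge $L'$ so that it contains $F_0$, splits the endomorphism algebra, is Galois over $\mathbf Q$, and makes some $\ell$-adic monodromy group connected. At a place of degree one, write the Frobenius polynomial as $X^4-a_1X^3+a_2X^2-pa_1X+p^2$. Genericity means that $p$ divides none of
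$$a_2,\qquad a_2-1,\qquad 1\pm a_1+a_2,\qquad a_1^2-4a_2.$$
By the Weil bounds, if $p$ divides one of these, that quantity equals $cp$ with $|c|\le40$.

The monodromy group has rank three, so the functions $a_1,a_2,\nu$ on it are algebraically independent. The exceptional Frobenius elements thus lie in finitely many proper hypersurfaces. By Chebotarev they have density zero. ∎

**Theorem 6.2.3.** *Let $A$ be a challenging abelian surface over a totally real field $F_0$. There is a totally real Galois extension $F'/F_0$ such that $A_{F'}$ is modular and some $\rho_{A,p}|_{G_{F'}}$ is absolutely irreducible.*

*Proof.* *Step 1: the primes and a first base change.* Fix a polarization of $A$. Choose a finite Galois extension $L/F_0$ over which $A$ has split semistable reduction, and over which the polarization is pulled back from a principal one by an isogeny $A\to A'$. Fix an elliptic curve $E_0/\mathbf Q$.

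Choose a large prime $q\ge7$. Then choose a large prime $p\ne q$ as in Lemma 6.2.2, split completely in $L(A[q],E_0[q])$. Here "large" means unramified in $L$, prime to the degree of the polarization and to the bad places of $A$ and $E_0$, and allowed by Lemma 6.2.1 at each bad place of $A'$.

Choose $f\ge2$, divisible by the residue degrees of $F_0$ at $q$, such that $4q^{f/2}>qp^2$ and $A[p]$ is trivial over $\mathbf Q_{q^f}$ at each place above $q$. In particular $q^f\equiv1\pmod p$.

Apply Theorem 6.1.1 to the affine line. We obtain a totally real Galois extension $F/F_0$, linearly disjoint from $F_0(A[p])$, with the following completions: those of $L$ at the bad places of $A$, $\mathbf Q_p$ above $p$, and $\mathbf Q_{q^f}$ above $q$. Then $F\neq\mathbf Q$. Let $\Sigma_A$ be the set of bad places of $A_F$.

*Step 2: local points.* For each $v$ in $\Sigma_A$ or above $pq$, we choose elliptic curves $E_{v,1},E_{v,2}$ and a principally polarized surface $B_v$ over $F_v$, with symplectic isomorphisms
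$$B_v[p]\cong A[p],\qquad B_v[q]\cong E_{v,1}[q]\oplus E_{v,2}[q].$$

* For $v\in\Sigma_A$, take $B_v=A'$ and use Lemma 6.2.1.
* For $v\mid p$, take $B_v=A'$ and $E_{v,i}=E_0$. All the $q$-torsion modules are trivial.
* For $v\mid q$, take $B_v=E_{v,1}\times E_{v,2}$, with the curves constructed next.

For $i=1,2$ choose an integer $t_i$ with $|t_i|<2q^{f/2}$, $t_i\equiv i+1\pmod q$ and $t_i\equiv1+q^f\pmod{p^2}$. By Deuring's theorem, there is an ordinary elliptic curve over $\mathbf F_{q^f}$ with trace $t_i$ and maximal endomorphism ring. If $\varpi$ is its Frobenius, then $(\varpi-1)/p$ has integral trace and norm, so the $p$-torsion is rational. Let $E_{v,i}$ be a lift of this curve. The unit roots of $B_v$ are $2$ and $3$ modulo $q$, so $B_v$ is generic.

*Step 3: a modular starting point.* Let $F_1/F$ be a totally real quadratic extension in which all the places of Step 2 split. We construct an elliptic curve $E/F_1$ such that:

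(a) at the two places above each such $v$, the curve $E$ has the same $q$-torsion as $E_{v,1}$ and $E_{v,2}$ respectively, and the same reduction if $v\mid pq$;

(b) $E$ has potentially good reduction outside $\Sigma_A$;

(c) the projective image of $G_{F_1}$ on the $q$-torsion of $E$ and of its conjugate contains $\mathrm{PSL}_2(\mathbf F_q)^2$, and its projective image on $E[3]$ contains $\mathrm{PSL}_2(\mathbf F_3)$.

After a small perturbation, we may assume that $j(E_{v,i})\ne0,1728$. Consider the $j\in F_1$ that are close to the $j(E_{v,i})$ at the given places and integral at all other finite places. They include a coset of a nonzero ideal of $\mathcal O_{F_1}$. Condition (c) holds at the generic point of the plane $\mathrm{Res}_{F_1/F}\mathbf A^1$, so it holds outside a thin set. By Hilbert irreducibility for integral points [Se3, §9.6], the coset is not thin. Choose $j$ accordingly, and then choose the quadratic twist by weak approximation to obtain (a).

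Put $B_0=\mathrm{Res}_{F_1/F}E$. By (c), the image of $\bar\rho_{B_0,q}$ contains $\mathrm{SL}_2(\mathbf F_q)^2$. Since $q$ is unramified in $F_1$, the image is $\Gamma_q$.

*Step 4: the switch.* Let $Z/F$ classify principally polarized surfaces $B$ with symplectic isomorphisms $B[p]\cong A[p]$ and $B[q]\cong B_0[q]$. Step 2 gives local points of $Z$ at $\Sigma_A$ and above $pq$. At a real place $B_0$ gives a point, because an involution with multiplier $-1$ is unique up to symplectic conjugacy.

Apply Proposition 6.1.2, with $\Sigma$ consisting of $\Sigma_A$ and the places above $pq\infty$. Above $pq$ impose the open condition of good ordinary reduction. Take $F^{\rm avoid}=F_1(A[p],B_0[3q])$. We obtain a totally real field $F'$, Galois over $F_0$, in which $\Sigma$ splits completely, and a surface $B/F'$.

An abelian variety with potentially good reduction and unramified $\ell$-torsion has good reduction, provided $\ell\ge3$ is prime to the residue characteristic [ST]. Using $B[p]\cong A[p]$, we see that $B$ has good reduction outside $\Sigma_A$. Using $B_0[q]\cong B[q]$, we see the same for $B_0$ over $F'$. At the places above $\Sigma_A$, both residual representations are unobstructed, by Lemma 6.2.1. Both are still large over $F'$. Finally, $B$ is generic above $pq$, since its residual unit roots are determined by its torsion.

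An elliptic curve over a totally real field is modular if its $3$-torsion remains absolutely irreducible after adjoining $\zeta_3$ [FLS, Thm. 3]. By (c), $E$ is therefore modular over $F_1F'$. Its automorphic induction to $\mathrm{GL}_4(\mathbf A_{F'})$ is cuspidal [AC] and has archimedean parameters $\phi\oplus\phi$. It is symplectic, because its exterior square $L$-function is $\zeta_{F_1F'}(s)$ times a twisted Asai $L$-function, which does not vanish at $s=1$ [Sh]. So $B_0$ is modular over $F'$.

Theorem 1.1.3 at $q$ now shows that $B$ is modular. Theorem 1.1.3 at $p$ then shows that $A_{F'}$ is modular. ∎

### 6.3. Potential modularity and meromorphic continuation

*Proof of Theorems 1.1.1 and 1.1.2.* Replacing a curve by its Jacobian, it suffices to treat an abelian surface $A/F$. Put $\rho=H^1(A_{\overline F},\overline{\mathbf Q}_\ell)$. By Poincaré duality, Theorem 1.1.1 reduces to the continuation and functional equations of $L(s,\rho)$ and $L(s,\wedge^2\rho)$.

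We use Brauer's theorem as in [Ta]. It is enough to find a Galois extension $F'/F$ with the following property. Over each intermediate field $F''$ with $F'/F''$ solvable, these two $L$-functions and their twists by characters of $\mathrm{Gal}(F'/F'')$ have the expected continuation and functional equation. Self-duality makes the resulting sign $\pm1$.

If $A$ is challenging, take $F'$ from Theorem 6.2.3. By Lemma 2.2.3, $A$ is modular over each $F''$, compatibly with the local Langlands correspondence at every finite place. Theorem 1.1.2 holds with $\Pi_1=\Pi|\det|$. Theorem 1.1.1 follows because the exterior square transfer from $\mathrm{GL}_4$ to $\mathrm{GL}_6$ exists and is compatible with the local correspondence [Kim, He].

The other surfaces need only $\mathrm{GL}_1$ and $\mathrm{GL}_2$, as in Johansson's work [Jo]. We divide them according to $\mathrm{End}(A_{\overline F})\otimes\mathbf R$.

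*The algebra is $\mathbf C\times\mathbf C$ or $M_2(\mathbf C)$.* Then $A$ has potential complex multiplication. Over a finite Galois extension, $\rho$ is a sum of algebraic Hecke characters. Both $\rho$ and $\wedge^2\rho$ correspond to representations of the Weil group of $F$, whose $L$-functions have the required properties by the theorems of Hecke and Brauer.

*The algebra is $\mathbf C\times\mathbf R$, or $\mathbf R\times\mathbf R$ with trivial Galois action.* Then $\rho=r_1\oplus r_2$, where the $r_i$ are two-dimensional and cut out by endomorphisms over $F$. They have Hodge numbers $(1,1)$, so they lie in odd, regular, irreducible compatible systems. Such systems become simultaneously modular over a totally real Galois extension $F'$ [BLGGT, Thm. 5.4.1], and hence over each $F''$ by solvable descent. Since
$$\wedge^2\rho=\det r_1\oplus\det r_2\oplus(r_1\otimes r_2),$$
Rankin–Selberg theory completes this case.

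*The algebra is $M_2(\mathbf R)$.* On an open subgroup, $\rho=r_0\oplus r_0$, where $r_0$ is irreducible on every open subgroup and is isomorphic to its $G_F$-conjugates. By Tate's theorem that $H^2(G_F,\mathbf Q/\mathbf Z)=0$, the restriction of $r_0$ to some smaller $G_{L'}$ extends to a representation $r$ of $G_F$. Then $\rho=r\otimes\sigma$ for an Artin representation $\sigma$. The projective image of $\sigma$ is a finite subgroup of $\mathrm{PGL}_2(\mathbf R)$, so it is cyclic or dihedral.

The representation $r$ is a summand of $H^1(\mathrm{Res}_{L'/F}A)$. By Faltings' theorem it lies in a compatible system, which is again odd, regular and irreducible. So $r$ becomes modular over some totally real Galois $F'$. Solvable base change makes $\rho$ automorphic over the compositum of $F'$ with the field cut out by $\sigma$. Finally,
$$\wedge^2\rho=(\mathrm{Sym}^2r\otimes\det\sigma)\oplus(\det r\otimes\mathrm{Sym}^2\sigma).$$
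Over each $F''$, the $L$-functions we need are therefore products of Rankin–Selberg, symmetric square and Artin $L$-functions. ∎
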